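# The super-Brownian limit of critical Gaussian free field clusters at and above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that large critical clusters of the Gaussian free field on the metric graph of $\mathbb Z^d$ converge to super-Brownian motion for every $d\ge6$, both as measures and as compact sets. This confirms a prediction of Werner for $d>6$ and covers the upper critical dimension. We deduce exact asymptotics for the one-arm probability, the volume tail and the near-critical susceptibility. In dimension six all constants are explicit. The main step is a law of large numbers comparing the Dirichlet energy carried by a cluster with its mass.

## 1. Introduction

Join neighbouring vertices of $\mathbb Z^d$ by unit segments to form the metric graph. Let $\Delta h(x)=\sum_{y\sim x}(h(y)-h(x))$, $G=(-\Delta)^{-1}$, $G(x)=G(0,x)$, and
$$g=G(0),\qquad b=\sqrt{2/(\pi g)}.$$
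The Gaussian free field $\varphi$ has covariance $G$ on the vertices and is interpolated along edges by independent standard Brownian bridges.

A *cluster* is the closure of a component of $\{\varphi\ne0\}$. These are also the clusters of the critical loop soup [Lu1]. Write $\mathcal C_x$ for the cluster of $x$, and $\mathcal C=\mathcal C_0$. Let $\mathcal C^a$ be the component of $0$ in $\{\varphi>a\}$ and $|\mathcal C^a|$ its number of vertices. The critical level is $a=0$. With $B_R$ the closed Euclidean ball, the one-arm probability is
$$\theta(R)=\mathbb P(\mathcal C^0\not\subset B_R)=\tfrac12\,\mathbb P(\mathcal C\not\subset B_R).$$

### Previous results

The order of $\theta$ is known in all dimensions $d\ge 3$.

- For $d=3,4,5$ it is $R^{1-d/2}$, by Cai and Ding [CD2] and, for $d=3$, by Drewitz, Prévost and Rodriguez [DPR2].
- For $d>6$ it is $R^{-2}$, and the volume tail has order $n^{-1/2}$, by Cai and Ding [CD1]. Rodriguez, Shi and Zhang [RSZ] extended the one-arm estimate to general graphs.
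- For $d=6$, [RSZ] proved $\theta(R)\le CR^{-2}\log R$ and announced $\theta(R)\asymp R^{-2}\sqrt{\log R}$. Gao [Ga] independently proved the latter, and showed that a box of radius $R$ contains order $\log R$ macroscopic clusters with volume of order $R^4/\sqrt{\log R}$.

Scaling limits of the clusters were obtained by Lupu [Lu2] for $d=2$ and by Cai and Ding [CD3] for $d=3,4,5$. For $d>6$, Werner [W1, W2] predicted that large clusters are described by integrated super-Brownian excursion. Gao [Ga] makes the same prediction for $d=6$ and leaves it to future work. To my knowledge, neither the limit nor any of the asymptotics in Theorems 2 and 3 was known for any $d\ge6$.

For Bernoulli percolation, super-Brownian limits were recently proved in high dimensions ($d\ge11$ for the nearest-neighbour model) [BH, CCFK], following [HS]. Superprocess limits at a critical dimension are known for long-range percolation [Hu].

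### The limit

Let $X$ be the total occupation measure of super-Brownian motion under its canonical measure $\mathbb N$. In terms of the Brownian snake excursion measure $\mathbb N_0$ of [LG], our normalisation is $\mathbb N=8\mathbb N_0$ and $X=\frac1{16}\int_0^\sigma\delta_{\hat W_s}ds$. Given its total mass $X(1)$, the measure $X$ is a rescaled integrated super-Brownian excursion. Let $\mathbf G=(-\Delta)^{-1}$ on $\mathbb R^d$. We use these standard facts [LG, Chapters IV–VI].

**(S1)** For bounded continuous $\psi\ge0$, the function $v(x)=\mathbb N[1-e^{-X(\psi(x+\cdot))}]$ solves
$$-\Delta v+\tfrac12v^2=\psi.\tag{1.1}$$
Also $\mathbb N[X(\psi)]=\mathbf G\psi(0)$ and $\mathbb N(X(1)>t)=\sqrt{2/(\pi t)}$.

**(S2)** $\mathbb N(\operatorname{supp}X\not\subset B_r)=v_d\,r^{-2}$. Here $v_d$ is the value at $0$ of the unique positive solution of $\Delta v=v^2/2$ in the unit ball that blows up at the boundary. For $d=6$ this solution is $48(1-|x|^2)^{-2}$, so $v_6=48$.

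**(S3)** $\mathbb N$-a.e., $X(B_r)/r^5\to\infty$ as $r\to0$. This holds because $\hat W$ is Hölder continuous of every order below $1/4$.

### New results

For $R\ge2$ put
$$\gamma_R=\sqrt{\frac{32\pi^3}{\log R}}\quad(d=6),\qquad\qquad\gamma_R=\gamma\quad(d\ge7),$$
where $\gamma=\gamma(d)\in(0,\infty)$ is constructed in Section 3. Finite measures carry the weak topology, and compact sets the Hausdorff metric.

**Theorem 1 (scaling limit).** *Let $d\ge6$ and $\nu_R=(b\gamma_RR^4)^{-1}\sum_{x\in\mathcal C\cap\mathbb Z^d}\delta_{x/R}$. For every bounded continuous function $\Psi$ of a finite measure and a compact set that vanishes in a neighbourhood of $(0,\{0\})$,*
$$\lim_{R\to\infty}\frac{\gamma_RR^2}{b}\,\mathbb E\big[\Psi(\nu_R,\mathcal C/R)\big]=\mathbb N\big[\Psi(X,\operatorname{supp}X)\big].$$

In particular, conditionally on $\mathcal C\not\subset B_R$, or on $\nu_R(1)\ge1$, the rescaled cluster converges in law to $(X,\operatorname{supp}X)$ under the corresponding conditioning of $\mathbb N$.

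**Theorem 2 (critical asymptotics).** *For $d\ge6$,*
$$\theta(R)\sim\frac{v_d}{\sqrt{2\pi g}\;\gamma_RR^2},\qquad\mathbb P(|\mathcal C^0|\ge n)\sim\Big(\frac{b^3}{2\pi\,\gamma_{n^{1/4}}\,n}\Big)^{1/2}.$$
*For $d=6$ these read*
$$\theta(R)\sim\frac{6}{\pi^2\sqrt g}\,\frac{\sqrt{\log R}}{R^2},\qquad\mathbb P(|\mathcal C^0|\ge n)\sim\frac{1}{2\sqrt2\,\pi^2g^{3/4}}\,\frac{(\log n)^{1/4}}{\sqrt n}.$$

**Theorem 3 (near-critical asymptotics).** *Let $d\ge6$ and $\tau_a(x)=\mathbb P(x\in\mathcal C^a,\ |\mathcal C^a|<\infty)$. For small $a\ne0$, define the correlation length $\xi$ by $\gamma_\xi\,\xi^2|a|=1$. For every bounded continuous $\psi$, as $a\to0$ from either side,*
$$\xi^{-2}\sum_x\psi(x/\xi)\,\tau_a(x)\longrightarrow\frac1{\pi g}\,(1-\Delta)^{-1}\psi(0).$$
*In particular,*
$$\sum_x\tau_a(x)\sim\frac1{\pi g\gamma|a|}\quad(d\ge7),\qquad\quad\sum_x\tau_a(x)\sim\frac{\sqrt{\log(1/|a|)}}{8\pi^{5/2}g\,|a|}\quad(d=6).$$

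### Method

Let $\mu=\sum_{x\in\mathcal C}|\varphi_x|\delta_x$, and let $\mathcal E_{\mathcal C}(h)$ be the energy of the harmonic extension of $h|_{\mathcal C}$. For small $h(0)$, the Cameron–Martin formula gives
$$\mathbb E\big[1-\exp\{-\mu(-\Delta h)-\tfrac12\mathcal E_{\mathcal C}(h)\}\big]\sim b\,h(0).$$
If $\mathcal E_{\mathcal C}(h)\approx\gamma_R\,\mu(h^2)$, this becomes (1.1). We prove this law of large numbers in Sections 3 and 4. Section 5 deduces convergence of the mass, Section 6 rules out long arms of negligible mass, and Section 7 treats $a\ne0$. No earlier one-arm estimate is used.

Several ingredients come from earlier work.

- The tilting identity is a form of the exploration martingale of [LW, DW] and extends a formula of [DPR1].
- Representing a connection by an added path is the viewpoint of Werner's switching identity [W2]. We use it through Dynkin's isomorphism, as in [Ga].
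- The weight $|\varphi_0|$ and the argument of Lemma 6.1 are adapted from [CD2, DPR3, RSZ]. The induction on scales in Section 6 is in the spirit of [KN].
- Section 4 is inspired by Lawler's treatment of random walk in four dimensions [La].

## 2. Tools

Throughout, $d\ge6$. We write $\lesssim$ for an inequality up to a constant, $\langle x\rangle=\max(1,|x|)$, $B(z,r)=z+B_r$ and $(f,h)=\sum_xf(x)h(x)$. Sums over points run over vertices. Functions on $\mathbb Z^d$ are extended linearly along edges. We use freely the discrete Harnack inequality and the estimate $G(x)=\mathbf G(x)+O(|x|^{-d})$, which gives $|\nabla G(x)|\lesssim\langle x\rangle^{1-d}$ [La].

### Potential theory

Let $K$ be a compact subset of the metric graph with finitely many components. Let $G_K$ be the Green function killed on $K$, and let $H_Kh$ be the harmonic extension of $h|_K$ that vanishes at infinity. The hitting probability of $K$ is $u_K=H_K1=Ge_K$, where $e_K$ is the equilibrium measure. Since $u_K\le1$, the measure $e_K$ gives bounded mass to each edge. On an edge, $u_K$ is at most $2d$ times its value at either endpoint.

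Put $\mathcal E_K(h)=\int|(H_Kh)'|^2$. This is the least energy of a function that equals $h$ on $K$ and vanishes at infinity. It is a nonnegative quadratic form, increasing in $K$, and $\mathcal E_K(1)=\operatorname{cap}K$. For finitely supported $f$,
$$\mathcal E_K(Gf,h)=(f,H_Kh),\qquad\mathcal E_K(Gf)=(f,(G-G_K)f).\tag{2.1}$$
For a finitely supported signed measure $\rho$ on $K$,
$$\mathcal E_K(G\rho,h)=\rho(h),\qquad\rho(h)^2\le\mathcal E_K(h)\,\rho(G\rho).\tag{2.2}$$
Setting $h$ to zero at vertices that are neither in $\mathcal C$ nor adjacent to a vertex of $\mathcal C$ shows that
$$\mathcal E_{\mathcal C}(h)\lesssim\sum_{x\in\mathcal C}\max_{|y-x|\le1}h(y)^2.\tag{2.3}$$

### The field

Let $\varphi^K$ be the field with zero boundary condition on a closed set $K$. We use three known results.

**(F1)** [Lu1] All clusters are bounded. Given $|\varphi|$, their signs are independent and uniform. Restricting the loop soup gives a coupling with $|\varphi^K|\le|\varphi|$.

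**(F2)** (Strong Markov property [LW].) Let $K$ be a compact stopping set, such as a cluster or a partly explored cluster. Given the $\sigma$-field $\mathcal F_K$ of $K$ and $\varphi|_K$, the field has the law of $H_K\varphi+\varphi^K$.

**(F3)** [LW, (18)] Prescribe nonnegative values on disjoint compact sets $K_1,K_2$. The probability that a path on which the field is positive joins $K_1$ to $K_2$ is
$$1-\exp\Big\{-2\sum_{p\in\partial K_1,\ p'\in\partial K_2}c_{K_1\cup K_2}(p,p')\,\varphi_p\varphi_{p'}\Big\}.$$
Here the sum is over topological boundary points. The effective conductance $c_K(p,p')$ is the mass of Brownian excursions from $p$ to $p'$ outside $K$. See [DPR3] or [RSZ, Section 4] for the infinite-volume form.

For a cluster $A$, let $\mu_A=\sum_{x\in A}|\varphi_x|\delta_x$. Put
$$\mu=\mu_{\mathcal C},\qquad\nu=\sum_{x\in\mathcal C}\delta_x,\qquad\mathbf M[\,\cdot\,]=\mathbb E[\,|\varphi_0|\,\cdot\,].$$
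Averaging over signs gives $\mathbb P(x\in\mathcal C)=\frac2\pi\arcsin(G(x)/g)\lesssim G(x)$, as well as
$$\mathbf M\mu(x)=G(x),\qquad\mathbf M\nu(x)=\mathbb E\mu(x)=bG(x),\qquad\mathbb E\sum_A\mu_A(f)\mu_A(f')=(f,Gf').\tag{2.4}$$

Given $\varphi_0=s$, the field is $sG(\cdot)/g+\varphi^{\{0\}}$. So if $F\ge0$ is an increasing function of $|\varphi|1_{\mathcal C}$, its conditional mean given $|\varphi_0|$ is increasing. Hence
$$\mathbb E[F;\,|\varphi_0|\le\varepsilon]\lesssim\varepsilon\,\mathbf MF\qquad(0<\varepsilon\le1).\tag{2.5}$$

**Tilting.** Let $h=Gf$ with $f$ finitely supported. Let $F(\varphi)\ge0$ depend only on $\mathcal C^0$ and the field on it, and vanish if $\varphi_0\le0$. Then
$$\mathbb E\,F(\varphi-h)=\mathbb E\big[F(\varphi)e^{-\Lambda}\big],\qquad\Lambda=\mu(f)+\tfrac12\mathcal E_{\mathcal C}(h).\tag{2.6}$$
Indeed, the Cameron–Martin density is $\exp\{-(f,\varphi)-\frac12(f,Gf)\}$. By (F2) and (2.1), its conditional mean given $\mathcal F_{\mathcal C}$ is $e^{-\Lambda}$ on $\{\varphi_0>0\}$.

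**Clusters meeting a set.** For a deterministic closed set $K$ and $f\ge0$, put
$$\mu^K=\sum_{A:\,A\cap K\ne\emptyset}\mu_A,\qquad\Phi_f(K)=\mathbb E\,\mu^K(f).$$
Both are increasing and subadditive in $K$. Given one cluster, the absolute value of the field outside it is dominated by an independent copy of $|\varphi|$, by (F1) and (F2). Therefore, for $f,f'\ge0$,
$$\mathbb E[\mu^K(f)\mu^K(f')]\le\Phi_f(K)\Phi_{f'}(K)+\mathbb E\sum_{A:\,A\cap K\ne\emptyset}\mu_A(f)\mu_A(f').\tag{2.7}$$

### Adding a path

Under $P_x$, let $\omega$ be Brownian motion on the metric graph started at $x$, and let $\varphi$ be an independent field. Local times are normalised by $E_x\ell_y=G(x,y)$. Under $P_{x,y}$ the path is conditioned to hit $y$ and is stopped at its last visit there. This is the Doob transform by $G(\cdot,y)$.

Let $Z_0,Z_1,\dots$ be the nearest-neighbour walk traced by $\omega$, and let $s_n$ be the local time gained at $Z_n$ during step $n$. Given $Z$, the $s_n$ are independent exponentials of rate $2d$.

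Put $\hat\varphi=\sqrt{\varphi^2+2\ell}$. By (F1) and Dynkin's isomorphism [MR, Chapter 8],
$$\mathbb E\big[|\varphi_x\varphi_y|F(|\varphi|);\,y\in\mathcal C_x\big]=\mathbb E[\varphi_x\varphi_yF(|\varphi|)]=G(x,y)\,E_{x,y}F(\hat\varphi).\tag{2.8}$$
The same holds for $\varphi^K$, with the path killed on $K$.

Hats denote quantities computed from the cluster of $x$ for $\hat\varphi$. Almost surely $\{\ell>0\}$ is connected and dense in the range of $\omega$. So $\hat{\mathcal C}$ is the union of $\omega$ and the clusters it meets, and
$$\mu^\omega\le\hat\mu\le\mu^\omega+\sum_n\sqrt{2s_n}\,\delta_{Z_n}.\tag{2.9}$$

Let $P_x^*$ be $P_{x,0}$ reweighted by $1+s_0^{-1/2}$ and normalised. This changes neither the law of $Z$ nor the law of the path after it first reaches a neighbour of $x$. Since $\hat\varphi_x\ge\sqrt{2s_0}$, (2.8) gives, for $F\ge0$,
$$\mathbf M\big[(\mu(x)+\nu(x))F(|\varphi|)\big]\lesssim G(x)\,E_x^*F(\hat\varphi).\tag{2.10}$$

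Let $\omega'$ be the piece of $\omega$ corresponding to an interval $J$ of steps between two stopping times of $Z$. A cluster that contains a vertex and meets $\omega'$ contains some $Z_n$, $n\in J$, or one of its neighbours. So (2.4) gives
$$\Phi_f(\omega')\lesssim\sum_{n\in J}Gf(Z_n).\tag{2.11}$$

Under $P_{x,y}$ the mean number of visits to $z$ is $2d\,G(x,z)G(z,y)/G(x,y)\lesssim G(x,z)+G(z,y)$. With the Markov property, this gives for $q\ge0$
$$E_{x,y}\sum_nq(Z_n)\lesssim Gq(x)+Gq(y),\qquad E_{x,y}\Big(\sum_{n\in J}q(Z_n)\Big)^2\lesssim\|Gq\|_\infty\,E_{x,y}\sum_{n\in J}q(Z_n).\tag{2.12}$$
These bounds also hold under $P_x^*$ with $y=0$, and under $P_x$ without the term $Gq(y)$. Inserting factors $\sqrt{2s_n}$ changes only the constants.

## 3. The law of large numbers

Let $\mathcal H_R$ be the set of functions $h:\mathbb Z^d\to[-1,1]$ that are supported in $B_R$ and are $1/R$-Lipschitz. Put $I_R=\sum_{x,y\in B_R}\mu(x)G(x,y)\mu(y)$.

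**Proposition 3.1.** *As $R\to\infty$, uniformly in $h\in\mathcal H_R$:*

*(a) $\mathbf M\,|\mathcal E_{\mathcal C}(h)-\gamma_R\,\mu(h^2)|=o(\gamma_RR^2)$;*

*(b) $\mathbf M\,|\nu(h)-b\,\mu(h)|=o(R^2)$;*

*(c) $\mathbf MI_R\lesssim R^2/\gamma_R$.*

*Parts (a) and (b) also hold with $\mathbb E$ in place of $\mathbf M$.*

The last assertion follows from the others. On $\{|\varphi_0|>\varepsilon\}$ we have $\mathbb P\le\varepsilon^{-1}\mathbf M$. On the complement, apply (2.5) to $\mathcal E_{\mathcal C}(h)$, $\mu(B_R)$ and $\nu(B_R)$.

This section proves (b) for all $d\ge6$, and (a) and (c) for $d\ge7$.

**Lemma 3.2.** *Let $F_0$ be a square-integrable function of $|\varphi|$ restricted to a finite box of the metric graph around $0$, and let $F_x$ be its translates. Then $\kappa=\lim_{x\to\infty}\mathbf M[F_x;\,x\in\mathcal C]/G(x)$ exists, and uniformly in $h\in\mathcal H_R$,*
$$\mathbf M\Big|\sum_{x\in\mathcal C}h(x)F_x-\kappa\,\mu(h)\Big|=o(R^2).$$

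*Proof.* Let $O_x=\operatorname{sgn}(\varphi_x)F_x$, which has mean zero. By (F1), $\mathbf M[F_x;x\in\mathcal C]=\mathbb E[\varphi_0O_x]$. The projection of $O_0$ on the first Wiener chaos is a finite sum $\sum_z\beta_z\varphi_z$ plus a linear functional of the bridges in the box. Hence $\kappa$ exists and equals $\sum_z\beta_z$. Replacing $F_0$ by $F_0-\kappa|\varphi_0|$, we may assume $\kappa=0$.

The first chaos then contributes $o(G(x))$ to $\mathbb E[O_0O_x]$. The Gaussian spaces of the boxes around $0$ and $x$ have maximal correlation $O(G(x))$. The correlation between their $k$-th chaoses is at most the $k$-th power of this [Ja]. So $\mathbb E[O_0O_x]=o(G(x))$. With $W_A(h)=\sum_{x\in A}h(x)F_x$, (F1) gives
$$\mathbb E\sum_AW_A(h)^2=\mathbb E\Big(\sum_xh(x)O_x\Big)^2=o(R^{d+2}).$$

Fix $\delta\in(0,1)$ and let $B=B_{\delta R}$. The first paragraph, applied to $|F_0|$, shows that $\mathbf M[|F_x|;x\in\mathcal C]\lesssim G(x)$. So for $z\in B$, by translation invariance,
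$$\mathbf M|W_{\mathcal C}(h)|\le\mathbf M|W_{\mathcal C}(h(\cdot+z))|+C\delta R^2=\mathbb E\big[|\varphi_z|\,|W_{\mathcal C_z}(h)|\big]+C\delta R^2.$$
The last expectations sum over $z\in B$ to $\mathbb E\sum_A\mu_A(B)|W_A(h)|$. This is $o(R^{d+2})$ by Cauchy–Schwarz and (2.4). Average over $z\in B$, let $R\to\infty$, and then let $\delta\to0$. ∎

Taking $F_0=1$ proves (b).

**Proof of (a) and (c) for $d\ge7$.** By (2.9), (2.11), (2.12) and the bound $\mathbb P(y\in\mathcal C_z)\lesssim G(y,z)$,
$$E_x^*[\hat\mu(y)+\hat\nu(y)]\lesssim\langle y-x\rangle^{4-d}+\langle y\rangle^{4-d}.\tag{3.1}$$
Summing against $G(z,y)$ and using $6-d\le-1$ gives
$$E_x^*[G\hat\mu(z)+G\hat\nu(z)]\lesssim\langle z-x\rangle^{-1}+\langle z\rangle^{-1}.\tag{3.2}$$
Taking $z=x$ and using (2.10) proves (c).

*Step 1: reduction to the equilibrium measure.* Write $u=u_{\mathcal C}$ and $e=e_{\mathcal C}$. Then
$$e(h^2)\le\mathcal E_{\mathcal C}(h)\le e(h^2)+\int u^2|h'|^2.$$
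The right side is the energy of $hu$. The left inequality is (2.2) with $\rho=he$, because $\rho(G\rho)\le e(h^2Ge)=e(h^2)$.

Since $u\lesssim G\nu$, (2.10) and (3.2) give
$$\mathbf M[u(z)^2]\lesssim\sum_xG(z,x)G(x)\big(\langle z-x\rangle^{-1}+\langle z\rangle^{-1}\big)\lesssim\langle z\rangle^{3-d}.$$
Hence $\mathbf M\int u^2|h'|^2\lesssim R$.

Let $K$ be a compact connected set containing a vertex. Each atom of $e_K$ is a vertex, or the end of a partial edge of $K$ issuing from a unique vertex. Move the atom to that vertex, and call the resulting bounded function $q_K$. Moving the atoms changes $e(h^2)$ by $O(\nu(B_{R+2})/R)$. Thus
$$\mathbf M\,|\mathcal E_{\mathcal C}(h)-(q_{\mathcal C},h^2)|\lesssim R.\tag{3.3}$$

*Step 2: localisation.* Let $K_x^L$ be the cluster of $x$ for the field restricted to $x+[-L,L]^d$, where $L\ge2$. Put $F_x^L=q_{K_x^L}(x)$.

If $K\subset K'$, then $e_K$ is the hitting distribution on $K$ of Brownian motion started from $e_{K'}$. Therefore $F_x^L$ decreases in $L$, and
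$$0\le F_x^L-q_{\mathcal C_x}(x)\lesssim\sum_{y\in\mathcal C_x\setminus K_x^{L-1}}G(x,y).$$
We claim that
$$\lim_{L\to\infty}\limsup_{x\to\infty}E_x^*\sum_{y\in\hat{\mathcal C}\setminus\hat K_x^{L-1}}G(x,y)=0.\tag{3.4}$$
By (3.1), the terms with $|y-x|>m$ contribute $O(m^{-1}+|x|^{-1})$. There are no other terms if, for some $m'<L-3$, both of the following hold:

- every cluster of $\varphi$ containing a vertex of $B(x,m)$ lies in $B(x,m')$;
- the path does not return to $B(x,m')$ after it first reaches a vertex outside $B(x,L-3)$.

The first event has probability close to one for large $m'$, by (F1). So does the second for large $L$ and $|x|$, by (2.12). This proves (3.4).

*Step 3: conclusion.* Let $\gamma^L$ be the constant $\kappa$ of Lemma 3.2 for $F^L$. It decreases to a limit $\gamma\ge0$. Lemma 3.2, (3.3), (3.4) and (2.10) give
$$\mathbf M|\mathcal E_{\mathcal C}(h)-\gamma\mu(h^2)|=o(R^2).$$
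For $h(x)=(1-|x|/R)^+$, (2.2) and Cauchy–Schwarz give $R^4\lesssim(\mathbf M\mu(h))^2\le\mathbf M\mathcal E_{\mathcal C}(h)\cdot\mathbf MI_R$. Since $\mathbf MI_R\lesssim R^2$, it follows that $\gamma>0$. ∎

## 4. The law of large numbers in dimension six

In this section $d=6$. We show that the potential $G\mu$ at a typical point of the cluster is concentrated around a slowly growing number $S$. It follows that $\gamma_R\sim1/S$, and this relation in turn determines $S$.

Put $f_0(z)=G(z)1_{\{|z|\le1\}}$ and $f_k(z)=G(z)1_{\{2^{k-1}<|z|\le2^k\}}$ for $k\ge1$. Then
$$Gf_k(z)\lesssim\frac{4^k}{(2^k+|z|)^4},\qquad GGf_k(z)\lesssim\frac{4^k}{(2^k+|z|)^2},\qquad(f_j,Gf_k)\lesssim4^{-|j-k|}.\tag{4.1}$$
Under $P_0$, define
$$Y_k=\mu^\omega(f_k),\qquad S_n=\sum_{k\le n}E_0Y_k,\qquad V_n=\operatorname{Var}\sum_{k\le n}Y_k.$$

Let $t(z)=\mathbf Mu_{\mathcal C}(z)$, so that $E_y\mu^\omega(z)=t(y-z)$ for vertices $y,z$. Split each atom of $e_{\mathcal C}$ linearly between the endpoints of its edge and take the $\mathbf M$-mean. This gives $t=G\bar e$ with $0\le\bar e(z)\lesssim G(z)$. Consequently
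$$G(z)\lesssim t(z)\lesssim\langle z\rangle^{-2},\qquad|\nabla t(z)|\lesssim\langle z\rangle^{-3},\tag{4.2}$$
where the lower bound holds because $0\in\mathcal C$. Put $\alpha_k=2^{-4k}\sum_{|z|\le2^k}t(z)$. Then
$$4^{-k}\lesssim\alpha_k\lesssim1,\qquad E_0Y_k\lesssim\alpha_k,\qquad S_n\asymp\sum_{k\le n}\alpha_k.\tag{4.3}$$

For finitely supported $f\ge0$, let $Q(f)=\mathbb E\sum_A\mu_A(f)^4$. By (2.7) and Hölder's inequality, any random path $\omega'$ independent of the field satisfies
$$E\,\mu^{\omega'}(f)^2\le E\,\Phi_f(\omega')^2+Q(f)^{1/3}\big(E\,\Phi_f(\omega')\big)^{2/3}.\tag{4.4}$$
We also have
$$Q(f)=3\,\mathbb E\sum_A\mu_A(f)^2\,\mathcal E_A(Gf)\le3(f,Gf)^2.\tag{4.5}$$
To see this, expand the fourth moment of $(f,\varphi)$ over signs and use (F2):
$$3(f,Gf)^2=Q(f)+3\,\mathbb E\sum_{A\ne A'}\mu_A(f)^2\mu_{A'}(f)^2=Q(f)+3\,\mathbb E\sum_A\mu_A(f)^2(f,G_Af).$$
Then apply (2.4) and (2.1).

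**Lemma 4.1.** *$V_n\lesssim\sum_{k\le n}\alpha_k^{19/18}$. In particular $V_n\lesssim S_n$.*

*Proof. Step 1: one scale.* Let $r=2^k$, $f=1_{B_r}$, $\alpha=\alpha_k$ and $p(y)=E_y\Phi_f(\omega)$. On vertices $p=\bar e*Gf$, and $p(0)=\alpha r^4$.

Put $\lambda=1+|y|/r$. Since $Gf(z)\asymp r^6(r+|z|)^{-4}$, we have $p(y)\lesssim\lambda^4\alpha r^4$. By (4.2), also $p(y)\lesssim\lambda^{-2}r^4$. Hence $\sup p\lesssim\alpha^{1/3}r^4$. This bound extends to points inside edges.

Write $\Phi_f(\omega)^2$ as the mean of a sum over pairs of clusters from two independent fields. Apply the strong Markov property when $\omega$ first hits one of the pair. For $x\in B_r$ this gives
$$E_x\Phi_f(\omega)^2\le2p(x)\sup p\lesssim\alpha^{4/3}r^8.\tag{4.6}$$

Let $m=\sum_{x,y\in B_r}G(x,y)P_{x,y}$, which has mass $O(r^8)$. By the definition of the Doob transform,
$$m(\omega\text{ meets }A)=\mathcal E_A(Gf),\qquad m(\omega\text{ meets }A\text{ and }A')\le\|Gf\|_\infty\sum_{x\in B_r}P_x(\omega\text{ meets }A\text{ and }A').$$
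The second bound and (4.6) give $\int\Phi_f(\omega)^2\,dm\lesssim\alpha^{4/3}r^{16}$.

By (2.8), $Q(f)=\int\hat\mu(f)^2\,dm$. Use (2.9) and (2.12), and then (2.7) and (4.5):
$$Q(f)\le2\int\mu^\omega(f)^2\,dm+Cr^{12}\le2\int\Phi_f(\omega)^2\,dm+\tfrac23Q(f)+Cr^{12}.$$
Since $\alpha\gtrsim r^{-2}$, this yields $Q(f)\lesssim\alpha^{4/3}r^{16}$. Now (4.4) gives $E_0\mu^\omega(f)^2\lesssim\alpha^{10/9}r^8$. Thus
$$E_0Y_k^2\lesssim\alpha_k^{10/9}.\tag{4.7}$$

*Step 2: two scales.* Let $j<k$ and write $\Phi_k=\Phi_{f_k}$. By (2.7), (2.4) and (4.1),
$$E_0[Y_jY_k]\le E_0[\Phi_j(\omega)\Phi_k(\omega)]+C4^{j-k}.$$
Split $\omega$ into $\omega'$ and $\omega''$ at its first vertex outside $B_r$, where now $r=2^{(j+k)/2}$. By (2.11), (2.12) and (4.1), $\Phi_j(\omega)$ and $\Phi_k(\omega)$ are bounded in $L^2$. By the same bounds, $\Phi_j(\omega'')$ and $\Phi_k(\omega')$ have second moments $O(2^{j-k})$. Subadditivity therefore gives
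$$E_0[\Phi_j(\omega)\Phi_k(\omega)]\le E_0[\Phi_j(\omega')\Phi_k(\omega'')]+C2^{(j-k)/2}.$$
For $|y|\le r+1$, the gradient bound in (4.2) gives $E_y\Phi_k(\omega)=(t*f_k)(y)\le E_0Y_k+Cr2^{-k}$. By the Markov property, $\operatorname{Cov}(Y_j,Y_k)\le C2^{(j-k)/2}$.

Take a weighted geometric mean of this bound and the Cauchy–Schwarz bound from (4.7), with weights $1/20$ and $19/20$:
$$\operatorname{Cov}(Y_j,Y_k)\le C\,2^{-|j-k|/40}(\alpha_j\alpha_k)^{19/36}.$$
Summing over $j,k\le n$ proves the lemma. ∎

**Lemma 4.2.** *For $R=2^n\ge2$ and $h\in\mathcal H_R$,*
$$\mathbf M\,|S_n\mathcal E_{\mathcal C}(h)-\mu(h^2)|\lesssim R^2\,\frac{1+V_n}{S_n},\qquad\mathbf MI_R\lesssim R^2S_n.$$

*Proof.* By (2.4), (2.7), (2.9), (2.11) and (2.12), for all $x,z$ and $r\ge1$,
$$E_x^*\,\hat\mu(B(z,r))^2\lesssim r^8.\tag{4.8}$$

*Step 1: concentration of the potential.* For $|x|\le2R$, let $f_k^x=f_k(\cdot-x)$, $f^x=\sum_{k\le n}f_k^x$ and $L_x=\log(4R/\langle x\rangle)$. We claim that
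$$E_x^*\big(\hat\mu(f^x)-S_n\big)^2\lesssim V_n+L_x^2.\tag{4.9}$$
For $|x|<10$ this follows from (4.8) and $S_n\lesssim n$.

Otherwise, split $\omega$ into $\omega^0,\omega^1,\omega^2$ at its first visit to a neighbour of $x$ and at its first vertex outside $B(x,|x|/2)$. Work under either $P_x^*$ or $P_x$. By (2.12) and (4.1), the mean of $\sum_iGf_k^x(Z_i)$ is $O(4^{-k})$ along $\omega^0$ and $O(1\wedge4^k|x|^{-2})$ along $\omega^2$. By (4.5), $Q(f_k^x)\lesssim1$. So (4.4), (2.11) and (2.12) give
$$\|\mu^{\omega^0}(f^x)\|_2+\|\mu^{\omega^2}(f^x)\|_2\lesssim\sum_{k\le n}\Big(4^{-k/3}+(1\wedge4^k|x|^{-2})^{1/3}\Big)\lesssim L_x.$$
The last term of (2.9) contributes $O(1)$ in $L^2$, because $\|Gf^x\|_\infty\lesssim1$. Thus, under either law, $\hat\mu(f^x)$ and $\mu^\omega(f^x)$ are within $O(L_x)$ of $\mu^{\omega^1}(f^x)$ in $L^2$.

The law of $\omega^1$ under $P_x^*$ has bounded density with respect to its law under $P_x$, namely $G(\text{endpoint})/G(x)$. Under $P_x$, the variable $\mu^\omega(f^x)$ has mean $S_n$ and variance $V_n$. This proves (4.9).

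Since $I_{R/2}\le\sum_{|x|\le R/2}\mu(x)\mu(f^x)$, the bound on $\mathbf MI_R$ follows from (2.10), (4.9), $V_n\lesssim S_n$ and $S_{n+1}\asymp S_n$.

*Step 2: an approximate harmonic extension.* Let $U=G(h\mu)$ and $w=S_nh-U$. For $|x|\le2R$ and $|y-x|\le1$,
$$|U(y)-h(x)\mu(f^x)|\lesssim\sum_{|z-x|\le3R}\big(\langle z-x\rangle^{-5}+R^{-1}\langle z-x\rangle^{-3}\big)\mu(z).$$
With $\hat\mu$ in place of $\mu$, the right side is bounded in $L^2(P_x^*)$, by (4.8) on dyadic balls. Also $S_n|h(y)-h(x)|\lesssim1$. For $|x|>2R$ and $|y-x|\le1$, we have $|w(y)|\lesssim|x|^{-4}\mu(B_R)$. Hence (2.10), (4.8) and (4.9) give
$$\mathbf M\sum_x(\mu(x)+\nu(x))\max_{|y-x|\le1}w(y)^2\lesssim\sum_{|x|\le2R}G(x)(V_n+L_x^2)+\sum_{|x|>2R}\frac{R^8}{|x|^{12}}\lesssim R^2(1+V_n).$$

By (2.2), $\mathcal E_{\mathcal C}(U,\cdot)=\mu(h\,\cdot)$. Expanding $\mathcal E_{\mathcal C}(U+w)$ gives
$$S_n^2\,\mathcal E_{\mathcal C}(h)-S_n\,\mu(h^2)=\mathcal E_{\mathcal C}(w)+\mu(hw).$$
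By (2.3), the inequality $|hw|\le h^2+w^2$ and the previous display, the right side has $L^1(\mathbf M)$ norm $O(R^2(1+V_n))$. ∎

**Lemma 4.3.** *We have $S_n\to\infty$, $V_n=o(S_n)$ and $S_n^2\sim n\log2/(32\pi^3)$.*

*Proof.* Let $R=2^n$. Apply Lemma 4.2 at scale $4R$ to a cutoff equal to $1$ on $B_{R+1}$. Since $V_n\lesssim S_n$, we get $\mathbf M\operatorname{cap}(\mathcal C\cap B_R)\lesssim R^2/S_n$. Conversely, (2.2) gives $(\mathbf M\mu(B_R))^2\le\mathbf M\operatorname{cap}(\mathcal C\cap B_R)\cdot\mathbf MI_R$. Hence
$$\mathbf M\operatorname{cap}(\mathcal C\cap B_R)\asymp R^2/S_n.\tag{4.10}$$

For any $K$ we have $\sum_{z\in B_R}u_K(z)=e_K(G1_{B_R})$. Apply this to $\mathcal C\cap B_R$ and to the intersections of $\mathcal C$ with larger dyadic annuli. By (4.10),
$$\frac1{S_n}\lesssim\alpha_n\lesssim R^{-4}\sum_{j\ge n}R^6\,2^{-4j}\,\frac{4^j}{S_j}\lesssim\frac1{S_n}.$$
By (4.3), $S_n$ cannot stay bounded. So $S_n\to\infty$ and $\alpha_n\to0$. Hence $S_{n+1}\sim S_n$, and Lemma 4.1 gives $V_n=o(S_n)$.

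It remains to compute $S_n-S_{n-1}=\mathbf M(f_n,u_{\mathcal C})$. Fix a large power of two $\lambda$. Let $\chi=\chi_0(\cdot/\lambda R)$, where $\chi_0$ is a fixed smooth function with $1_{B_2}\le\chi_0\le1_{B_3}$. Then
$$-\Delta(\chi\,Gf_n)=f_n+\zeta,\qquad|\zeta|\lesssim R^2(\lambda R)^{-6}1_{B_{4\lambda R}}.$$
By (2.1),
$$\big|(f_n,u_{\mathcal C})-\mathcal E_{\mathcal C}(\chi\,Gf_n,\chi)\big|\le(f_n,H_{\mathcal C}(1-\chi))+(|\zeta|,u_{\mathcal C}).$$
Both terms on the right have $\mathbf M$-mean $O(\lambda^{-2}/S_n)$. For the first, bound $H_{\mathcal C}(1-\chi)$ by the probability of hitting $\mathcal C\setminus B_{\lambda R}$, and use (4.10) on dyadic annuli. For the second, use $\alpha_j\lesssim1/S_j$.

The functions $\chi$ and $R^2\chi\,Gf_n$ lie in $C_\lambda\mathcal H_{4\lambda R}$. Lemma 4.2 and polarisation give
$$S_n\,\mathbf M\,\mathcal E_{\mathcal C}(\chi\,Gf_n,\chi)=\sum_xG(x)\chi(x)^2Gf_n(x)+o(1)=(f_n,G*G)+O(\lambda^{-2})+o(1).$$
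In dimension six, $G(z)\sim(4\pi^3)^{-1}|z|^{-4}$ and $(G*G)(z)\sim(16\pi^3)^{-1}|z|^{-2}$, and the unit sphere has area $\pi^3$. So $(f_n,G*G)\to\log2/(64\pi^3)$.

Letting $\lambda\to\infty$ gives $S_n(S_n-S_{n-1})\to\log2/(64\pi^3)$. Therefore $S_n^2-S_{n-1}^2\to\log2/(32\pi^3)$. ∎

Thus $1/S_n\sim\gamma_{2^n}$. Since $\mathcal H_R\subset2\mathcal H_{2^n}$ for $2^{n-1}<R\le2^n$, Lemma 4.2 completes the proof of Proposition 3.1.

## 5. Convergence of the mass

From now on $d\ge6$ is arbitrary. Define
$$X_R=\frac1{\gamma_RR^4}\sum_x\mu(x)\delta_{x/R},\qquad\mathbf m_R=\gamma_RR^2\,\mathbf M,\qquad\mathbf p_R=b^{-1}\gamma_RR^2\,\mathbb P.$$
Let $\mathbf n_R$ denote either $\mathbf m_R$ or $\mathbf p_R$. By (2.4), for continuous compactly supported $\psi$,
$$\mathbf n_R[X_R(\psi)]\to\mathbf G\psi(0).\tag{5.1}$$
Since $\gamma_R$ is slowly varying, Proposition 3.1 gives, for every fixed $\lambda$,
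$$\mathbf n_R\,|\mathcal E_{\mathcal C}(h)-\gamma_R\mu(h^2)|\to0\quad\text{uniformly over }h\text{ with }\gamma_RR^2h\in\lambda\mathcal H_{\lambda R}.\tag{5.2}$$

**Proposition 5.1.** *Let $0\le\psi\in C_c^\infty(\mathbb R^d)$, and let $W(X)$ be either $1-e^{-X(\psi)}$ or $X(\psi)$. The law of $X_R$ under the finite measure $W(X_R)\,\mathbf n_R$ converges weakly to the law of $X$ under $W(X)\,\mathbb N$, for the vague topology on measures. Moreover,*
$$\lim_{T\to\infty}\limsup_{R\to\infty}\mathbf n_R[X_R(\psi);\,X_R(\psi)>T]=0.\tag{5.3}$$

*Proof.* Let $v$ be as in (S1). It is smooth and $0\le v\le\mathbf G\psi\lesssim\langle x\rangle^{2-d}$. Interior estimates for (1.1) give $|\nabla v|\lesssim\langle x\rangle^{1-d}$. Take a smooth $\chi_0$ with $1_{B_2}\le\chi_0\le1_{B_3}$. For large $\lambda$, the function $v_\lambda=\chi_0(\cdot/\lambda)v$ satisfies
$$\big|-\Delta v_\lambda+\tfrac12v_\lambda^2-\psi\big|\lesssim\lambda^{-d}1_{B_{3\lambda}}.$$

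On $\mathbb Z^d$ put $h(x)=v_\lambda(x/R)/(\gamma_RR^2)$ and $f=-\Delta h$, and let $\Lambda$ be as in (2.6). By Taylor's formula, (5.1) and (5.2),
$$\limsup_R\mathbf n_R|\Lambda-X_R(\psi)|\le C\lambda^{2-d},\qquad\limsup_R\mathbf n_R[\mu(|f|)]\le C,$$
with $C$ independent of $\lambda$.

Apply (2.6) with $F=\varphi_0^+$ in the case of $\mathbf m_R$, and with $F=1_{\{\varphi_0>0\}}$ in the case of $\mathbf p_R$. By sign symmetry, $\mathbf M[1-e^{-\Lambda}]=h(0)(1+o(1))$ and $\mathbb E[1-e^{-\Lambda}]=b\,h(0)(1+o(1))$. In both cases,
$$\mathbf n_R[1-e^{-\Lambda}]\to v(0).$$
Next apply (2.6) to $F\mu(|f|)$. This functional is increasing and $h\ge0$, so
$$\mathbf n_R[\mu(|f|)e^{-\Lambda}]\le\mathbf n_R[\mu(|f|)].$$

Since $-\Lambda\le\mu(|f|)$, distinguishing the cases $\Lambda\ge-T$ and $\Lambda<-T$ gives
$$|e^{-\Lambda}-e^{-X_R(\psi)}|\le e^T|\Lambda-X_R(\psi)|+T^{-1}\mu(|f|)e^{-\Lambda}.$$
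Integrate, and let $R$, $\lambda$ and $T$ tend to infinity in this order. We obtain
$$\mathbf n_R[1-e^{-X_R(\psi)}]\to\mathbb N[1-e^{-X(\psi)}].$$

Subtracting this statement for $\psi'$ from the one for $\psi+\psi'$ gives convergence of Laplace functionals under the first weight. This implies weak convergence.

The second weight is the first multiplied by a nonnegative continuous function of $X(\psi)$. Its total mass converges to the correct limit, by (5.1) and (S1). So this function is uniformly integrable, which gives the second convergence and (5.3). ∎

## 6. Arms carry mass

Fix $z\in\mathbb R^d$ and $\delta>0$ with $|z|\ge8\delta$. Fix a nonzero $0\le\psi\in C_c^\infty$ supported in $B(z,\delta)$. Constants may depend on these choices, and $R$ is large.

Let $D_i$ be the set of vertices in $B(Rz,i\delta R)$. Let $K$ be the cluster of $0$ for the field restricted to the metric subgraph spanned by the vertices outside $D_4$. Put
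$$M=\mathbb E[X_R(\psi)\mid\mathcal F_K],\qquad\vartheta(r)=\mathbf M(\mathcal C\text{ contains a vertex outside }B_r).$$
Since $\varphi_0$ is $\mathcal F_K$-measurable, (5.1) gives $\mathbf m_R(M>\varepsilon)\lesssim1/\varepsilon$.

By symmetry we assume $\varphi_0>0$ in conditional computations. Then $\eta=H_K\varphi\ge0$. By (F2), $\eta(y)=\mathbb E[\mu(y)\mid\mathcal F_K]$. As $\eta$ is harmonic in $D_4$, Harnack's inequality gives
$$\eta\asymp\gamma_RR^{4-d}M\quad\text{on }D_3.\tag{6.1}$$

**Lemma 6.1.** $\mathbb P(\mathcal C\cap D_1\ne\emptyset\mid\mathcal F_K)\lesssim M\big(M+\gamma_RR^2\vartheta(\delta R)\big)$.

*Proof.* Let $D^-$ be the union of $D_1$ and the negative clusters meeting it, and put $K'=K\cup D^-$. Almost surely $K$ and $D^-$ are disjoint. The boundary values on $K'$ are nonnegative, and on $\partial D^-$ they vanish outside $D_1$.

Let $\Gamma$ be the outer vertex boundary of $D_2$. For $y\in\Gamma$ put
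$$\rho(y)=\sum_{p\in\partial K}c_{K\cup\Gamma}(p,y)\,\varphi_p,$$
which is $\mathcal F_K$-measurable. Apply (F3), and decompose each excursion from $K$ to $D_1$ at its first visit to $\Gamma$:
$$\mathbb P(\mathcal C\cap D_1\ne\emptyset\mid\mathcal F_{K'})\le2\sum_{y\in\Gamma}\rho(y)\,1_{\{y\notin D^-\}}H_{K'}\varphi(y).$$
By (F2),
$$\mathbb E\big[1_{\{y\notin D^-\}}H_{K'}\varphi(y)\mid\mathcal F_K\big]=\eta(y)+\mathbb E\big[|\varphi_y|1_{\{y\in D^-\}}\mid\mathcal F_K\big]\le\eta(y)+\vartheta(\delta R).$$
The inequality holds because the negative part of $\eta+\varphi^K$ is at most $|\varphi^K|$, which is dominated by $|\varphi|$.

A last-exit decomposition gives $\eta=G_K\rho$ on $\Gamma$. Since $K$ stays outside $D_4$, we have $G_K\gtrsim R^{2-d}$ on $\Gamma\times\Gamma$. So (6.1) gives $\sum_y\rho(y)\lesssim\gamma_RR^2M$. Use (6.1) once more, together with $\gamma_R^2R^{6-d}\lesssim1$. ∎

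**Lemma 6.2.** $\displaystyle\lim_{\varepsilon\to0}\limsup_{R\to\infty}\mathbf m_R[M;\,M\le\varepsilon]=0$.

*Proof.* Let $X_R'$ be the restriction of $X_R$ to $K/R$. Let $D$ be the union of the closed edges touching $D_4$. Comparison with $\varphi^D$, using (F1), gives $\mathbf M[\mu(y);y\in K]\ge G_D(0,y)$. Therefore
$$\mathbf M[\mu(y);y\notin K]\le(G-G_D)(0,y)\lesssim R^{2-d}.$$
For fixed $r\in(0,\delta)$ and large $R$, Markov's inequality now gives
$$\mathbf m_R\big((X_R-X_R')(B_r)>r^5\big)\lesssim r^{d-5}.\tag{6.2}$$

The event $\{X_R'(B_r)\le r^5\}$ belongs to $\mathcal F_K$. Hence
$$\begin{aligned}\mathbf m_R[M;M\le\varepsilon]\le{}&\varepsilon\,\mathbf m_R\big(X_R(B_r)>r^5\big)+\mathbf m_R\big[X_R(\psi);X_R(B_r)\le2r^5\big]\\&+\mathbf m_R\big[X_R(\psi);(X_R-X_R')(B_r)>r^5\big].\end{aligned}$$
Let $R\to\infty$, then $\varepsilon\to0$, then $r\to0$. The first term vanishes by (5.1). The second vanishes by Proposition 5.1 and (S3). The third vanishes by (6.2) and (5.3). ∎

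**Lemma 6.3.** *For every $\varepsilon>0$,*
$$\lim_{s\to0}\limsup_{R\to\infty}\mathbf m_R\big(M>\varepsilon,\ X_R(B(z,6\delta))\le s\big)=0.$$

*Proof.* Put $\psi_R=\psi(\cdot/R)/(\gamma_RR^4)$ and $w=\eta1_{K^c}$, so that $M=(\psi_R,w)$. Choose a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $B(z,5\delta)$ and supported in the interior of $B(z,6\delta)$. Put
$$h=\chi(\cdot/R)\,G\psi_R,\qquad f=-\Delta h.$$
Then $|f|\lesssim(\gamma_RR^4)^{-1}1_{D_6}$, and (5.2) applies to $h$.

The field vanishes on $\partial K$ except at vertices adjacent to $D_4$. Away from these vertices, $w$ is continuous, nonnegative, zero on $K$ and harmonic off $K$. Thus $\Delta w\ge0$ outside $D_5$. The function $G\psi_R-h$ is nonnegative and vanishes on $D_5$. Both it and $w$ are potentials of finitely supported functions, so summation by parts gives
$$M-(f,w)=(G\psi_R-h,\,-\Delta w)\le0.$$

For $\lambda>0$, compute the conditional mean of $e^{-\lambda(f,\varphi)}$ given $\mathcal F_{\mathcal C}$ and given $\mathcal F_K$, as in (2.6). The tower property yields
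$$\mathbb E\Big[\exp\big\{-\lambda\mu(f1_{K^c})-\tfrac{\lambda^2}2\mathcal E_{\mathcal C}(h)\big\}\,\Big|\,\mathcal F_K\Big]=\exp\big\{-\lambda(f,w)-\tfrac{\lambda^2}2\mathcal E_K(h)\big\}\le e^{-\lambda M}.$$

Take $s\le1$ and $\lambda=s^{-1/2}$. If $X_R(B(z,6\delta))\le s$ and $|\mathcal E_{\mathcal C}(h)-\gamma_R\mu(h^2)|\le s$, the exponential on the left is at least a positive constant. By (5.2), the second condition fails on a set of $\mathbf m_R$-measure $o(1)$. So the $\limsup$ in the statement is at most $C\varepsilon^{-1}e^{-\varepsilon/\sqrt s}$. ∎

**Proposition 6.4.** *For $\mathbf n_R=\mathbf m_R$ or $\mathbf p_R$,*
$$\sup_{R\ge2}\mathbf n_R(\mathcal C\not\subset B_R)<\infty,\qquad\lim_{\lambda\to\infty}\limsup_{R\to\infty}\mathbf n_R(\mathcal C\not\subset B_{\lambda R})=0,\tag{6.3}$$
$$\lim_{s\to0}\limsup_{R\to\infty}\mathbf n_R\big(\mathcal C\cap D_1\ne\emptyset,\ X_R(B(z,6\delta))\le s\big)=0.\tag{6.4}$$

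*Proof.* Put $\Theta(R)=\gamma_RR^2\vartheta(R)$. For $\varepsilon\le1$, Lemma 6.1 gives
$$\mathbf m_R(\mathcal C\cap D_1\ne\emptyset,\ M\le\varepsilon)\lesssim(1+\Theta(\delta R))\,\mathbf m_R[M;M\le\varepsilon].\tag{6.5}$$

Take $\delta=1/10$, and cover the unit sphere by finitely many balls $B(z,\delta/2)$ with $|z|=1$. Sum (6.5) over these balls, and recall that $\mathbf m_R(M>\varepsilon)\lesssim1/\varepsilon$. By Lemma 6.2 we can fix $\varepsilon$ so small that, for all large $R$,
$$\Theta(R)\le C+\tfrac12\Theta(R/10).$$
So $\Theta$ is bounded. This gives (6.3) for $\mathbf m_R$.

For general $z$ and $\delta$, (6.4) for $\mathbf m_R$ now follows from (6.5) and Lemmas 6.2 and 6.3.

For $\mathbf p_R$, use $\mathbf p_R\le(b\varepsilon)^{-1}\mathbf m_R$ on $\{|\varphi_0|>\varepsilon\}$. On the complement, apply (2.5) to the increasing events $\{\mathcal C\not\subset B_{\lambda R}\}$ and $\{\mathcal C\cap D_1\ne\emptyset\}$. ∎

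**Proof of Theorem 1.** Let $W(X)=1-e^{-X(\psi)}$, where now $0\le\psi\in C_c^\infty$ is arbitrary. By (5.1) and (6.3), the laws of $(X_R,\mathcal C/R)$ under $W(X_R)\,\mathbf p_R$ are tight for the weak and Hausdorff topologies.

Let $(X,\mathcal K)$ be a subsequential limit. Proposition 5.1 identifies the law of $X$, and clearly $\operatorname{supp}X\subset\mathcal K$. The event
$$\{\mathcal K\text{ meets the interior of }B(z,\delta/2),\ X(B(z,6\delta))<s\}$$
is open. By (6.4), its limiting measure tends to zero with $s$. Taking all rational $z,\delta$ with $|z|\ge8\delta$ shows that $\mathcal K\setminus\{0\}\subset\operatorname{supp}X$. By (S3), also $0\in\operatorname{supp}X$. Hence $\mathcal K=\operatorname{supp}X$.

Proposition 3.1(b) gives $\mathbf p_R|\nu_R(\psi')-X_R(\psi')|\to0$ for all $\psi'\in C_c^\infty$. Together with (6.3), this yields
$$\mathbf p_R[W(X_R)\,\Psi(\nu_R,\mathcal C/R)]\to\mathbb N[W(X)\,\Psi(X,\operatorname{supp}X)].$$

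It remains to remove $W$. There is $r>0$ such that $\Psi(\nu_R,\mathcal C/R)\ne0$ forces $\nu_R(1)>r$ or $\mathcal C\not\subset B_{rR}$. Use (6.3), Proposition 3.1(b), and (6.4) for a finite cover of the sphere of radius $r$. They show that, for suitable $\lambda$ and $s>0$, this event implies $X_R(B_\lambda)>s$ outside a set whose $\mathbf p_R$-measure has arbitrarily small $\limsup$.

By (5.1), $\mathbf p_R(X_R(B_\lambda)>s)$ is bounded in $R$. On this event $1-W(X_R)$ is uniformly small if $\psi$ is large on $B_\lambda$. Letting $\psi\uparrow\infty$, and using dominated convergence under $\mathbb N$, completes the proof. ∎

**Proof of Theorem 2.** The events $\{\operatorname{supp}X\not\subset B_1\}$ and $\{X(1)\ge1\}$ are bounded away from $(0,\{0\})$. By (S1) and (S2), their boundaries are $\mathbb N$-null. Theorem 1 gives
$$\theta(R)\sim\frac{b\,v_d}{2\gamma_RR^2},\qquad\mathbb P(|\mathcal C^0|\ge b\gamma_RR^4)\sim\frac{b}{2\gamma_RR^2}\sqrt{\frac2\pi}.$$
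For the volume, choose $R$ with $b\gamma_RR^4=n$ and note that $\gamma_R\sim\gamma_{n^{1/4}}$. For $d=6$, substitute $v_6=48$ and the value of $\gamma_R$. ∎

## 7. Near-critical levels

Apply (2.6) with $h=a\,u_{B_N\cap\mathbb Z^d}$, restricted to clusters contained in $B_{N-2}$. On this event $\Lambda=a^2\operatorname{cap}(\mathcal C)/2$. Letting $N\to\infty$ recovers the change of measure of [DPR1]. In particular,
$$\tau_a(x)=\tfrac12\,\mathbb E\big[e^{-a^2\operatorname{cap}(\mathcal C)/2};\,x\in\mathcal C\big].\tag{7.1}$$
For $a>0$ it also gives $\mathbf M[e^{-a^2\operatorname{cap}(\mathcal C)/2}]=2\,\mathbb E(\varphi_0-a)^+$. Taking $a=T^{-1/2}$, we get
$$\mathbf M[T\wedge\operatorname{cap}\mathcal C]\lesssim\sqrt T.\tag{7.2}$$

**Lemma 7.1.** *There is $c>0$ such that, for all large $r$ and all $x$,*
$$P_{x,0}\big(\operatorname{cap}\hat{\mathcal C}\le c\gamma_r^2r^4\big)\lesssim e^{-c|x|/r}.$$

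*Proof.* Use primes for the field with zero boundary condition on the vertices outside $B_r$, and for the associated objects. Then $\mathbf M'\mu'(1)\asymp r^2$. Let $T=\varepsilon\gamma_r^2r^4$. By (F1), (2.2), (7.2) and Proposition 3.1(c),
$$\mathbf M'[\mu'(1);\operatorname{cap}\mathcal C'\le T]\le\mathbf M[T\wedge\operatorname{cap}\mathcal C]^{1/2}(\mathbf MI_r)^{1/2}\lesssim\varepsilon^{1/4}r^2.$$
Fix $\varepsilon$ small enough that $\mathbf M'[\mu'(1);\operatorname{cap}\mathcal C'>T]\gtrsim r^2$.

Run $\omega$ under $P_0$ until it reaches a vertex outside $B_r$, and let $\sigma$ be its total local time at vertices. Call the trial a *success* if this path, together with the clusters of $\varphi'$ that it meets, has capacity greater than $T$. Sum (2.8) for $\varphi'$ over the endpoint. Since extending the path can only increase the capacity,
$$\mathbf M'[\mu'(1);\operatorname{cap}\mathcal C'>T]\le E_0[\sigma;\text{success}].$$
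As $E_0\sigma^2\lesssim r^4$, the success probability is bounded below.

Now assume $|x|\ge10r$ and work under $P_{x,0}$. For $0\le i\le|x|/(10r)$, let $x_i$ be the first vertex of $\omega$ in $B_{|x|-5ir}$. The balls $B(x_i,r+1)$ are disjoint. Given $\omega$, (F1) shows that $|\varphi|$ dominates the absolute values of independent copies of $\varphi'$ centred at the $x_i$.

Consider the path from $x_i$ to its first vertex outside $B(x_i,r)$. Given the past, its law has density bounded below with respect to its law under $P_{x_i}$. So each of the successive trials succeeds with conditional probability bounded below. A single success gives $\operatorname{cap}\hat{\mathcal C}>T$. ∎

**Proof of Theorem 3.** Let $R=\xi$, so that $a^2=(\gamma_RR^2)^{-2}$. For $|x|\ge R$, apply Lemma 7.1 with $r=\sqrt{R|x|}$. Since $a^2\gamma_r^2r^4\gtrsim r/R$,
$$E_{x,0}\,e^{-a^2\operatorname{cap}(\hat{\mathcal C})/2}\lesssim e^{-c\sqrt{|x|/R}}.$$
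The first and last of the $s_n$ are independent exponentials, so $(\hat\varphi_x\hat\varphi_0)^{-1}$ is bounded in $L^{3/2}(P_{x,0})$. By (7.1), (2.8) and Hölder's inequality,
$$\tau_a(x)\lesssim G(x)\,e^{-c\sqrt{|x|/R}}.$$
For $|x|<R$ this bound is immediate from (7.1). It therefore suffices to treat $0\le\psi\in C_c^\infty$.

By (7.1) and Proposition 3.1(b),
$$R^{-2}\sum_x\psi(x/R)\tau_a(x)=\frac{b^2}2\,\mathbf p_R\big[X_R(\psi)\,e^{-a^2\operatorname{cap}(\mathcal C)/2}\big]+o(1).$$
Apply (5.2) to a cutoff $h$ equal to $|a|$ on $B_{\lambda R+1}$. On $\{\mathcal C\subset B_{\lambda R}\}$ we have $\mathcal E_{\mathcal C}(h)=a^2\operatorname{cap}\mathcal C$ and $\gamma_R\mu(h^2)=X_R(1)$. By (6.3), (5.3) and Proposition 5.1, the right side above converges to
$$\frac{b^2}2\,\mathbb N\big[X(\psi)e^{-X(1)/2}\big].$$

Finally, differentiate (1.1) with source $\frac12+\varepsilon\psi$ at $\varepsilon=0$, where $v\equiv1$. The derivative $w$ satisfies $0\le w\le\mathbf G\psi$ and $-\Delta w+w=\psi$. So the last expectation equals $(1-\Delta)^{-1}\psi(0)$. Since $b^2/2=1/(\pi g)$, the first assertion follows.

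Taking $\psi=1$ gives $\sum_x\tau_a(x)\sim\xi^2/(\pi g)$. For $d\ge7$ we have $\xi^2=1/(\gamma|a|)$. For $d=6$ we have $\xi^2\sim\sqrt{\log(1/|a|)}\,/\,(8\pi^{3/2}|a|)$. ∎
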